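\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,mathrsfs}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[Dispersive estimates on hyperbolic tessellations]{Dispersive estimates for magnetic Schr\"odinger operators on hyperbolic tessellations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the dispersive estimate
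$$
|\exp(-itL_B)(x,y)|\leq C(1+|t|)^{-1-\delta}e^{-c\,d(x,y)}
$$
for the Laplacian $L_B$ with any constant magnetic field $B$ on any regular tessellation of the hyperbolic plane. It rests on an exponential bound for the Green function which is uniform in $B$ and in the energy, also at energies in the spectrum. We also obtain uniform $\ell^{r'}\to\ell^r$ resolvent estimates for all $r>2$, Strichartz estimates in the optimal range, and asymptotic completeness for electric and magnetic perturbations in any $\ell^s$, $s<\infty$.
\end{abstract}
\maketitle

\section{Introduction}

The Feynman path integral of G\"uneysu and Keller \cite{GK} dominates a magnetic Schr\"odinger group on a weighted graph by a Schr\"odinger semigroup:
$$
|\exp(-itL_{v,\theta})(x,y)|\leq \exp(-tL_{-\mathrm{deg},0})(x,y).
$$
Among their stated goals were Kato--Strichartz estimates and a scattering theory on graphs other than $\mathbb Z^d$. The right hand side grows exponentially in $t$, so these goals require cancellation. Cancellation is understood where one has a Fourier transform or an explicit Green function, as on $\mathbb Z^d$ \cite{SK,KM,TT} and on regular trees \cite{Se,Ed,AS}, which carry no magnetic field. The regular tessellations of the hyperbolic plane have neither tool. They have resisted analysis because of their loops, cf.\ \cite[Section 3]{KLW}. \emph{We prove integrable time decay and the full range of Strichartz estimates on all of these graphs, for every constant magnetic field.}\vspace{2mm}

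Let $L_B$ be the magnetic Laplacian of such a tessellation with flux $B$ through each face. This is the hyperbolic Harper operator, studied numerically in \cite{SUTB}. With $d$ the hyperbolic distance, our main results, Theorems \ref{t:res} and \ref{t:disp}, give
\begin{align}
|(L_B-z)^{-1}(x,y)|&\leq Ce^{-c\,d(x,y)},\label{i1}\\
|\exp(-itL_B)(x,y)|&\leq C_B(1+|t|)^{-1-\delta}e^{-c\,d(x,y)/2},\label{i2}
\end{align}
where $C$ and $c$ depend neither on $B$ nor on $z\in\IC\setminus\IR$, and $\delta=\delta(B)>0$. We further obtain
\begin{itemize}
\item resolvent bounds $\ell^{r'}\to\ell^r$ for all $r>2$, uniform in $z$ and $B$,
\item Strichartz estimates in $L^a_t\ell^r_x$ for all $a\geq2$, $r>2$, where for $a>2$ the homogeneous estimate is uniform in $B$,
\item complete wave operators, and only finitely many eigenvalues, for electric and magnetic perturbations of any size in any $\ell^s$, $s<\infty$.
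\end{itemize}

We know of no earlier estimate of the type (\ref{i2}), or of the type (\ref{i1}) across the spectrum, on any of these graphs. The closest results are the following. Finitely supported eigenfunctions were excluded in \cite{KLPS}. For $B=0$, Nachmias \cite{Na} recently excluded all $\ell^2$-eigenfunctions, and noted that \cite{Bo} then gives a logarithmic modulus of continuity for the spectral measures. Becker and Oltman \cite{BO} found absolutely continuous spectrum for Anderson models on the $\{4,5\}$ tessellation. Gou\"ezel and Lalley \cite{GL} proved exponential decay of the Green function of random walks on cocompact Fuchsian groups up to the spectral radius. This corresponds to (\ref{i1}) for $B=0$ and real $z$ below the spectrum, where the Green function is positive. For the continuum analogues of (\ref{i2}) see \cite{AP,GWZZ}.\vspace{2mm}

The proof has three steps. First we show that a vector valued Wronskian on the tessellation is never close to a gradient on the dual graph (Proposition \ref{p:coer}). This bounds the Green function. Next, a Rellich type theorem (Proposition \ref{p:rell}) shows that no wave travels along a geodesic without radiating, which leads to (\ref{i1}). Finally, by (\ref{i1}) a quadratic equation for the Green function is of Fredholm type. So the singularities of the resolvent are bounded algebraic branch points, and (\ref{i2}) follows.

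Some ingredients have well-known precursors. The potential of a Wronskian is a discrete form of the one in Moutard's transformation. Finite rank commutators are central to the work of Connes and of Linnell \cite{Li} on free groups, and our quadratic equation is an analogue of the Schwinger--Dyson equations of free probability. Algebraic singularities of Green functions are known on trees, cf.\ \cite{ABS}.

\section{Main results}

\subsection{Regular tessellations}\label{s:tess}
Fix integers $p,q\geq3$ with $1/p+1/q<1/2$, and tessellate the hyperbolic plane $\IH$ by regular $p$-gons, $q$ at each vertex. Let $X$ be the set of vertices and $F$ the set of faces. For an oriented edge $e=(x,y)$, let $e_+$ and $e_-$ be the faces to its left and right. When measuring distances we identify edges and faces with their centers. Unless indicated otherwise, constants depend only on $p,q$.

The orientation preserving symmetries form a cocompact Fuchsian group $\Gamma$. It acts simply transitively on the oriented edges, hence transitively on the incident pairs $(x,f)\in X\times F$. By an \emph{axis} we mean the axis of a hyperbolic element of $\Gamma$. We use these standard facts.
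\begin{itemize}
\item[(G1)] The group $\Gamma$ and the dual graph are nonamenable. Thus, with $dk(e):=k(e_+)-k(e_-)$, one has $\|k\|_2\leq C\|dk\|_2$ for square summable $k$ on $F$ with values in any Hilbert space.
\item[(G2)] The pairs of endpoints of axes are dense in $\partial\IH\times\partial\IH$. Axes with a common endpoint coincide, and the $\Gamma$-orbit of an axis is locally finite.
\item[(G3)] (Rapid decay \cite{dlH,Jo}.) If $K$ is a kernel on $X$ such that $|K|$ is $\Gamma$-invariant and $K(x,y)=0$ for $d(x,y)>n$, then $\|K\|_{\ell^2\to\ell^2}\leq C(1+n)^C\|K(\cdot,y)\|_2$.
\item[(G4)] If $y_0$ is the point nearest to $y$ on a geodesic or geodesic segment, then $d(y,y')\geq d(y,y_0)+d(y_0,y')-\log4$ for all $y'$ on it.
\end{itemize}

\subsection{Magnetic Schr\"odinger operators}
For $v:X\to\IR$ and a real antisymmetric function $\theta$ on the oriented edges, let
$$
L_{v,\theta}f(x)=\sum_{y\sim x}\big(f(x)-e^{i\theta(x,y)}f(y)\big)+v(x)f(x)
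$$
in $\ell^2=\ell^2(X)$. Fix $\theta_1$ with circulation $1$ around each face and put $L_B:=L_{0,B\theta_1}$. Every constant field is gauge equivalent to one of these with $B\in[0,2\pi]$, and we restrict $B$ to this interval. We write $\|\cdot\|_{r'\to r}$ for the operator norm from $\ell^{r'}$ to $\ell^r$, where $1/r+1/r'=1$.

\subsection{Statement}

\begin{thm}\label{t:res}\emph{(Uniform resolvent estimates)}
There are $C,c>0$ such that for all $B$, all $z\notin\sigma(L_B)$, all $x,y\in X$ and all $n\geq0$,
$$
|(L_B-z)^{-1}(x,y)|\leq Ce^{-c\,d(x,y)},\qquad \sum_{x:\,n\leq d(x,y)<n+1}|(L_B-z)^{-1}(x,y)|^2\leq C.
$$
For each $r\in(2,\infty]$ there is $C_r$, independent of $B$ and $z$, with
\begin{equation}\label{sob}
\|(L_B-z)^{-1}\|_{r'\to r}\leq C_r.
\end{equation}
\end{thm}

In particular the spectrum is purely absolutely continuous. On the level of the unitary group we have:

\begin{thm}\label{t:disp}\emph{(Dispersive estimates)}
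For each $B$ there is $\delta>0$ such that (\ref{i2}) holds for all $t\in\IR$, $x,y\in X$, and such that for each $r\in(2,\infty]$
\begin{equation}\label{disp}
\|\exp(-itL_B)\|_{r'\to r}\leq C_{r,B}(1+|t|)^{-1-\delta}.
\end{equation}
\end{thm}

\begin{coro}\label{c:str}\emph{(Strichartz estimates)}
Let $a,b\in[2,\infty]$ and $r,r_1\in(2,\infty]$. The solution of $i\partial_t\psi=L_B\psi+h$, $\psi(0)=f$, satisfies
$$
\|\psi\|_{L^a(\IR;\ell^r)}\leq C_{a,b,r,r_1,B}\big(\|f\|_2+\|h\|_{L^{b'}(\IR;\ell^{r_1'})}\big).
$$
If $h=0$ and $a>2$, the constant can be chosen independent of $B$.
\end{coro}

\begin{thm}\label{t:scat}\emph{(Scattering)}
Let $1<s<\infty$ and $L':=L_{v,B\theta_1+\vartheta}$, where $v$ and $\vartheta$ are in $\ell^s$.

a) $L'$ has no singular continuous spectrum and only finitely many eigenvalues. The wave operators $\operatorname{s-lim}_{t\to\pm\infty}\exp(itL')\exp(-itL_B)$ exist and are complete. There is a finite set $\mathcal N\subset\IR$ such that $\exp(-itL')\phi(L')$ satisfies (\ref{disp}) for every smooth $\phi$ vanishing near $\mathcal N$, with constants depending on $L'$ and $\phi$.

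b) There is $\varepsilon_s>0$, independent of $B$, such that if $\|v\|_s+\|\vartheta\|_s\leq\varepsilon_s$, then the wave operators are unitary, and (\ref{sob}), (\ref{disp}) and Corollary \ref{c:str} hold for $L'$.
\end{thm}

\begin{remark}
1. The range of $(a,r)$ is optimal. For $r=2$, $a<\infty$ the estimate contradicts unitarity. For $a<2$ it fails on $f=\sum_{j\leq N}\exp(ijTL_B)\delta_x$ with $T$ large, since $\|f\|_2\sim N^{1/2}$ while $\|\psi\|_{L^a\ell^\infty}\geq cN^{1/a}$.\\
2. We do not determine $\delta$, and we do not claim that (\ref{disp}) is uniform in $B$. On regular trees the sharp value is $\delta=1/2$ \cite{AS}. Our constants come from compactness arguments and are not explicit.
\end{remark}

In the proofs we write $\theta:=B\theta_1$ and work with
$$
H:=q-L_B,\qquad Hf(x)=\sum_{y\sim x}e^{i\theta(x,y)}f(y),\qquad G(z):=(H-z)^{-1}.
$$

\section{Wronskians on tessellations}

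\subsection{Frames}
For $\gamma\in\Gamma$ choose $\beta_\gamma:X\to\IR$ with $\theta_1(\gamma x,\gamma y)-\theta_1(x,y)=\beta_\gamma(x)-\beta_\gamma(y)$ for $x\sim y$. The magnetic translations $U_\gamma\delta_x:=e^{iB\beta_\gamma(x)}\delta_{\gamma x}$ commute with $H$. They satisfy $U_\sigma U_\gamma=c_B(\sigma,\gamma)U_{\sigma\gamma}$ with unimodular numbers $c_B(\sigma,\gamma)$ that are continuous in $B$.

Fix a finite symmetric generating set $S$ of $\Gamma$. There is $K_0$ such that
\begin{equation}\label{gap}
\|P\|_{\HS}\leq K_0\sum_{\sigma\in S}\|P-\pi_\sigma P\pi_\sigma^*\|_{\HS}\quad\text{for all Hilbert--Schmidt operators }P,
\end{equation}
whenever $\pi_\sigma$ acts on $\ell^2(Y)$, $Y\in\{X,\Gamma\}$, as translation by $\sigma$ times a unimodular function. To see this, apply nonamenability to the modulus of the kernel of $P$. It lies in $\ell^2(Y\times Y)$, which embeds into a multiple of the regular representation. Taking for $P$ a projection, we see that (\ref{gap}) excludes nonzero invariant subspaces of finite dimension.

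\begin{definition}
A \emph{frame} with flux $B$ consists of a Hilbert space $\HH$, unitaries $\pi_\gamma$ on $\HH$ satisfying (\ref{gap}) and $\pi_\sigma\pi_\gamma=c_B(\sigma,\gamma)\pi_{\sigma\gamma}$, and unit vectors $\xi_x\in\HH$, $x\in X$, with $\pi_\gamma\xi_x=e^{iB\beta_\gamma(x)}\xi_{\gamma x}$.
\end{definition}

The $\xi_x$ then span an infinite dimensional space. Property (\ref{gap}) passes to Hilbert space ultraproducts, because it suffices to test it on finite rank operators. So an ultraproduct of frames with fluxes $B_n\to B$ is a frame with flux $B$.

Given a frame, a \emph{pair} $(u,k)$ consists of $u:X\to\IC$ and $k:F\to\HH$. For $e=(x,y)$ we define the Wronskian $W$ and the operator $D$ by
$$
Wu(e):=e^{i\theta(x,y)}u(y)\xi_x-e^{-i\theta(x,y)}u(x)\xi_y,\qquad D(u,k):=Wu-dk.
$$
The group acts projectively on pairs by $\gamma\cdot(u,k):=(U_\gamma u,\pi_\gamma k(\gamma^{-1}\cdot))$, and one checks that $D(\gamma\cdot(u,k))(\gamma e)=\pi_\gamma D(u,k)(e)$.

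We shall combine all translates of a pair into one object. Let $Z\subset\Gamma$ be trivial or generated by a hyperbolic element, and put $\Omega:=\Gamma/Z$. Assume that $Z$ multiplies $(u,k)$ by unimodular scalars, and that $(u,k)$ is square summable modulo $Z$. Choose representatives $\gamma_\omega$ of the cosets, put $(u_\omega,k_\omega):=\gamma_\omega\cdot(u,k)$, and define $\bu_x\in\ell^2(\Omega)$ and $\bk_f,\bj_e\in\ell^2(\Omega)\otimes\HH$ by
$$
\bu_x:=\sum_\omega u_\omega(x)\delta_\omega,\qquad \bk_f:=\sum_\omega\delta_\omega\otimes k_\omega(f),\qquad \bj_e:=\sum_\omega\delta_\omega\otimes D(u_\omega,k_\omega)(e).
$$
Then, for $e=(x,y)$,
\begin{equation}\label{tens}
\bk_{e_+}-\bk_{e_-}=e^{i\theta(x,y)}\bu_y\otimes\xi_x-e^{-i\theta(x,y)}\bu_x\otimes\xi_y-\bj_e .
\end{equation}
We have $\sigma\cdot(u_\omega,k_\omega)=b(\sigma,\omega)(u_{\sigma\omega},k_{\sigma\omega})$ with $|b|=1$. So the unitaries $\varrho_\sigma\delta_\omega:=\overline{b(\sigma,\omega)}\delta_{\sigma\omega}$ satisfy
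\begin{equation}\label{equi}
\varrho_\sigma\bu_x=e^{-iB\beta_\sigma(x)}\bu_{\sigma x},\qquad \pi_\sigma\xi_x=e^{iB\beta_\sigma(x)}\xi_{\sigma x},\qquad(\varrho_\sigma\otimes\pi_\sigma)\bk_f=\bk_{\sigma f}.
\end{equation}

\subsection{The coercivity estimate}
We need two lemmas. Elements of a Hilbert tensor product $\mathscr K\otimes\HH$ are regarded as Hilbert--Schmidt operators $\overline{\mathscr K}\to\HH$.

\begin{lemma}\label{l:rank}
Let $\pi_\sigma$ be unitaries on $\HH$ satisfying (\ref{gap}), let $\varrho_\sigma$ be unitaries on $\mathscr K$, and let $T\in\mathscr K\otimes\HH$. If $(\varrho_\sigma\otimes\pi_\sigma)T-T$ has finite rank for all $\sigma\in S$, then $T$ has finite rank.
\end{lemma}

\begin{proof}
Let $n$ bound these ranks. Then $TT^*-\pi_\sigma TT^*\pi_\sigma^*$ has rank at most $2n$. For $\lambda>0$ put $P_\lambda:=1-\lambda(\lambda+TT^*)^{-1}$, a Hilbert--Schmidt operator with $0\leq P_\lambda\leq1$. By the resolvent identity, $P_\lambda-\pi_\sigma P_\lambda\pi_\sigma^*$ has rank at most $2n$, and its norm is at most $1$. Thus (\ref{gap}) gives $\|P_\lambda\|_{\HS}\leq K_0|S|\sqrt{2n}$. As $\lambda\searrow0$, $\|P_\lambda\|_{\HS}^2$ increases to the rank of $T$.
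\end{proof}

\begin{lemma}\label{l:alg}
Let $M,M'$ be vector spaces. Let $\bu_x\in M$, $\xi_x\in M'$ and $\bk_f$ in the algebraic tensor product $M\otimes M'$ satisfy (\ref{tens}) with $\bj_e=0$, and (\ref{equi}) for some linear bijections $\varrho_\sigma,\pi_\sigma$. Then the $\bu_x$ or the $\xi_x$ span a finite dimensional space.
\end{lemma}

\begin{proof}
Let $A_f\subset M$ and $A'_f\subset M'$ be the smallest subspaces with $\bk_f\in A_f\otimes A_f'$. Their dimension is the rank $n$ of $\bk_f$, which does not depend on $f$. By (\ref{tens}),
\begin{equation}\label{incl}
A_{e_-}\subset A_{e_+}+\IC\bu_x+\IC\bu_y\quad\text{for }e=(x,y).
\end{equation}
By (\ref{equi}), the relation $\bu_x\in A_f$ holds for all incident pairs $(x,f)$ or for none. If it holds for all, then (\ref{incl}) shows that $A_f$ is independent of $f$, and we are done. The same applies to the relation $\xi_x\in A_f'$. So assume that $\bu_x\notin A_f$ and $\xi_x\notin A_f'$ for all incident pairs.

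Let $e=(x,y)$ and $f=e_+$. If $\bu_x,\bu_y$ were linearly independent modulo $A_f$, and $\xi_x,\xi_y$ were so modulo $A'_f$, then $\bk_{e_-}$ would have rank $n+2$. So one of the two pairs is dependent, say the first. Then
$$
A_f+\IC\bu_x=A_f+\IC\bu_y,
$$
and by (\ref{equi}) this holds for every oriented edge. Going around $f$, we see that $N_f:=A_f+\IC\bu_x$ does not depend on the vertex $x$ of $f$. Now (\ref{incl}) gives $N_{e_-}\subset N_{e_+}$ for all $e$. Thus $N_f$ is independent of $f$ and contains every $\bu_x$.
\end{proof}

For a weight $\chi:\IH\to(0,\infty)$ put $\|(u,k)\|_\chi^2:=\sum_x\chi(x)|u(x)|^2+\sum_f\chi(f)\|k(f)\|^2$, and define $\|j\|_\chi$ in the same way for functions $j$ on the edges.

\begin{prop}\label{p:coer}
There are $\kappa\in(0,1]$ and $C$ such that for every flux, every frame, every $\chi$ with $\kappa$-Lipschitz logarithm, and every pair with $\|(u,k)\|_\chi<\infty$,
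$$
\|(u,k)\|_\chi\leq C\|D(u,k)\|_\chi .
$$
\end{prop}

\begin{proof}
First let $\chi=1$. By (G1), $\|k\|_2\leq C(\|u\|_2+\|D(u,k)\|_2)$. So if the claim fails, there are frames with fluxes $B_n\to B$ and pairs with
$$
\|u_n\|_2=1,\qquad\|k_n\|_2\leq C,\qquad\|D(u_n,k_n)\|_2\to0.
$$
Form $\bu^n_x,\bk^n_f,\bj_e^n$ with trivial $Z$. Then $\|\bu_x^n\|^2=q$, $\|\bk_f^n\|_{\HS}\leq C$ and $\|\bj_e^n\|_{\HS}\to0$.

Pass to the ultraproducts $\HH$ of the frames and $\mathscr K$ of the spaces $\ell^2(\Gamma)$. The limit operators $\bk_f:\overline{\mathscr K}\to\HH$ are Hilbert--Schmidt, as one sees by testing on finite orthonormal systems. They satisfy (\ref{equi}), and (\ref{tens}) with $\bj_e=0$. Summing (\ref{tens}) along a dual path shows that $\bk_{\sigma f}-\bk_f$ has finite rank. By Lemma \ref{l:rank}, $\bk_f$ has finite rank. By Lemma \ref{l:alg}, the $\bu_x$ or the $\xi_x$ span a nonzero invariant space of finite dimension. This is impossible, since both $\varrho$ and $\pi$ satisfy (\ref{gap}).

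For general $\chi$ we argue as Combes and Thomas \cite{CT}. Since $D$ is local with bounded coefficients,
$$
\|D(\sqrt\chi u,\sqrt\chi k)-\sqrt\chi D(u,k)\|_2\leq C\kappa\|(u,k)\|_\chi .
$$
Apply the first case to $(\sqrt\chi u,\sqrt\chi k)$ and choose $\kappa$ small.
\end{proof}

\subsection{A Rellich type theorem}
The next lemma is a variant of the unique continuation principle of \cite{KLPS}.

\begin{lemma}\label{l:uc}
Let $\ell$ be a geodesic, $R\geq0$ and $z\in\IC$. Let $u:X\to\IC$ be supported within bounded distance of $\ell$, with $(H-z)u(y)=0$ whenever $d(y,\ell)>R$. Then $u(x)=0$ whenever $d(x,\ell)\geq R$.
\end{lemma}

\begin{proof}
For a vertex $x$, take the direction at $x$ pointing away from $\ell$ (either normal, if $x\in\ell$). Let $y$ be a neighbor seen from $x$ within the angle $\pi/q$ of this direction. For another neighbor $y'$ of $y$, the triangle $xyy'$ is isosceles with angle at least $2\pi/q$ at $y$. Its angle at $x$ is therefore strictly less than $\pi/2-\pi/q$. Only finitely many such triangles occur up to isometry. So $y$ and all these $y'$ are seen from $x$ within a fixed angle $\alpha<\pi/2$ of the chosen direction. By convexity of $d(\cdot,\ell)$, their distances to $\ell$ are at least $d(x,\ell)+\varepsilon$, with a fixed $\varepsilon>0$.

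If the claim fails, choose $x\in\operatorname{supp}u$ with $d(x,\ell)\geq R$ and $d(x,\ell)+\varepsilon>\sup_{\operatorname{supp}u}d(\cdot,\ell)$. Then $u$ vanishes at $y$ and at all $y'$. The equation at $y$ gives $u(x)=0$, a contradiction.
\end{proof}

\begin{prop}\label{p:rell}
Fix a frame, an axis $\ell_0$, $R\geq0$ and $z\in\IC$. Let $(u,k)$ be a square summable pair such that $D(u,k)$ and $(H-z)u$ vanish at distance $>R$ from $\ell_0$. Then $u(x)=0$ whenever $d(x,\ell_0)\geq R$.
\end{prop}

\begin{proof}
Step 1: Fourier decomposition. Let $\gamma_0$ be a hyperbolic element with axis $\ell_0$, let $Z:=\langle\gamma_0\rangle$, and let $T_0$ be the action of $\gamma_0$ on pairs. By Plancherel's theorem, $\sum_{n\in\mathbb Z}e^{-in\alpha}T_0^n(u,k)$ defines for almost every $\alpha\in[0,2\pi]$ an eigenvector of $T_0$ which is square summable modulo $Z$. These pairs satisfy the same support conditions, and their mean over $\alpha$ is $(u,k)$. So we may assume instead that $(u,k)$ is such an eigenvector. By Lemma \ref{l:uc} it suffices to show that $u$ is supported on finitely many $Z$-orbits, that is, that $\bu_x\in\ell^2(\Omega)$ is finitely supported.\vspace{1mm}

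Step 2: Finite dimension. By (G2), only finitely many of the lines $\ell_\omega:=\gamma_\omega\ell_0$ pass within distance $R$ of a given edge. Thus $\bj_e\in C_c(\Omega)\otimes\HH$, where $C_c$ denotes the finitely supported functions. By (\ref{tens}) and Lemma \ref{l:rank}, $\bk_f$ has finite rank. Apply Lemma \ref{l:alg} with $M:=\ell^2(\Omega)/C_c(\Omega)$ and $M':=\HH$. It shows that the classes of the $\bu_x$ span a $\varrho$-invariant subspace of $M$ of finite dimension $n$.\vspace{1mm}

Step 3: $n=0$. Otherwise, lift a basis to a square summable $\eta:\Omega\to\IC^n$, which has infinite support. Let $\gamma\in\Gamma$ be hyperbolic. By invariance there is an invertible matrix $A$ such that, for all but finitely many $\omega$, the vector $\eta(\gamma\omega)$ is a unimodular multiple of $A\eta(\omega)$. On an infinite $\langle\gamma\rangle$-orbit without exceptional points we get $A^m\eta(\omega)\to0$ both as $m\to+\infty$ and as $m\to-\infty$. This forces $\eta(\omega)=0$. The orbit of $\omega$ is infinite unless $\ell_\omega$ is the axis of $\gamma$, which happens for finitely many $\omega$. Hence $\operatorname{supp}\eta$ is contained in finitely many $\langle\gamma\rangle$-orbits.

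By (G2), for every sequence of distinct $\omega\in\operatorname{supp}\eta$, a subsequence of the lines $\ell_\omega$ therefore shrinks to a fixed point of $\gamma$ in $\partial\IH$. Applying this to two hyperbolic elements without a common fixed point gives a contradiction.
\end{proof}

\section{The resolvent estimates}

\subsection{Proof of boundedness}
Fix $B$, $z\notin\sigma(H)$ and $o\in X$. Put $G:=G(z)$ and
$$
g:=G\delta_o,\qquad N:=\|g\|_2,\qquad \nu(w):=|g(w)|^2/N^2,\qquad \xi_x:=G\delta_x/N .
$$
Then $\nu$ is a probability measure on $X$, and the $\xi_x$ form a frame with $\HH=\ell^2$ and $\pi_\gamma=U_\gamma$.

There is $R_0$ such that each $w\in X$ is joined to $o$ by a simple edge path within distance $R_0$ of the geodesic segment $[o,w]$. Let $p_w(e)\in\{0,\pm1\}$ be the unit flow from $o$ to $w$ along this path, and set
\begin{equation}\label{defj}
j(e):=\frac1N\sum_{w\in X}p_w(e)g(w)\delta_w,\qquad\text{so that}\quad\|j(e)\|^2=\sum_w\nu(w)p_w(e)^2 .
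\end{equation}

\begin{lemma}
There is $k\in\ell^2(F;\HH)$ with $D(g,k)=j$.
\end{lemma}

\begin{proof}
Let $W^w(e)$ be the $w$-th coordinate of $Wg(e)$. It is summable over the edges, since $g$ and $G(w,\cdot)$ are in $\ell^2$. From $Hg=zg+\delta_o$ and $GH=zG+1$ we get
$$
\sum_{y\sim x}W^w(x,y)=\frac{Hg(x)G(w,x)-g(x)(GH)(w,x)}{N}=\frac{g(w)}{N}\big(\delta_o(x)-\delta_w(x)\big).
$$
So $W^w-g(w)p_w/N$ is divergence free. By planarity it equals $dk^w$ for some $k^w:F\to\IC$. As $dk^w$ is summable and the dual graph has one end, we can normalize $k^w$ to vanish at infinity. Applying (G1) to $(|k^w|-\varepsilon)_+$ and letting $\varepsilon\searrow0$ gives $\|k^w\|_2\leq C\|dk^w\|_2$. Hence
$$
\sum_w\|k^w\|_2^2\leq C\Big(\|g\|_2^2+\sum_w\nu(w)d(o,w)\Big).
$$
This is finite, because $e^{\varepsilon d(o,\cdot)}g\in\ell^2$ for some $\varepsilon=\varepsilon(z)>0$ by the Combes--Thomas estimate \cite{CT}. Put $k:=\sum_wk^w\delta_w$.
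\end{proof}

For bounded admissible weights, Proposition \ref{p:coer} and (\ref{defj}) now give
\begin{equation}\label{key}
\|(g,k)\|_\chi^2\leq C\sum_w\nu(w)\sum_{e:\,d(e,[o,w])\leq R_0}\chi(e).
\end{equation}
For $\chi=\exp(-\kappa|d(o,\cdot)-n|)$ the inner sum is bounded by a constant. This proves the second estimate of Theorem \ref{t:res}.

\subsection{Proof of exponential decay}
Let $y(t)$, $t\geq0$, be a unit speed geodesic ray from $o$. For $t>0$ let $\Pi_t$ be the closed half-plane which is bounded by the perpendicular at $y(t)$ and does not contain $o$. For $t\leq0$ put $\Pi_t:=\IH$. The function $m(t):=\nu(\Pi_t)$ is nonincreasing and upper semicontinuous.

Take $\chi_t:=\exp(-\kappa d(\cdot,y(t)))$ in (\ref{key}). By (G4) the inner sum is at most $C\exp(-\kappa d(y(t),[o,w]))$. If $w\notin\Pi_s$ with $s\leq t$, then $d(y(t),[o,w])\geq t-s$ by convexity. Therefore
\begin{equation}\label{local}
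\|(g,k)\|^2_{\chi_t}\leq C\sum_{l=0}^\infty e^{-\kappa l}m(t-l-1).
\end{equation}
It remains to show that $m$ decays. The next lemma says that a fixed fraction of the mass leaves the ray.

\begin{lemma}\label{l:leak}
There is $R\geq2$ such that, for all $B$, all $z\notin\sigma(H)$ with $|z|\leq q+1$ and all rays, no $t\geq R$ with $m(t)>0$ satisfies both
\begin{align}
m(s)&\leq2e^{\kappa(t-s)/2}m(t)\quad\text{for all }s\leq t,\label{ca}\\
m(t+R)&\geq(1-1/R)\,m(t-R).\label{cb}
\end{align}
\end{lemma}

\begin{proof}
Otherwise there is a counterexample for each $R=n\geq2$, whose data we mark with the index $n$.\vspace{1mm}

Step 1: Passing to a limit. Since $|G|$ is $\Gamma$-invariant, we may move the poles $o_n$ and the rays so that $y_n(t_n)$ stays in a compact set. Along a subsequence, $B_n\to B$, $z_n\to z$, $y_n(t_n)\to y$, and the rays converge to an oriented geodesic $\ell$ through $y$. In $\IH\cup\partial\IH$, the poles $o_n$ tend to the initial point of $\ell$, and the half-planes $\Pi^n:=\Pi_{t_n+n}$ shrink to its final point. So $[o_n,w]$ converges to $\ell$, uniformly in $w\in\Pi^n$.

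Divide $g_n,k_n,j_n$ by $m_n(t_n)^{1/2}$. By (\ref{local}) and (\ref{ca}) they are locally bounded. Let $u,k,j$ be their limits in the ultraproduct frame. Then
\begin{equation}\label{lim}
(H-z)u=0,\qquad D(u,k)=j,\qquad\|(u,k)\|_\chi<\infty\ \text{ for }\chi=e^{-\kappa d(\cdot,y)}.
\end{equation}
Fix an edge $e$ and consider (\ref{defj}) for large $n$. The vertices $w\notin\Pi_{t_n-n}$ do not contribute. By (\ref{cb}), those in $\Pi_{t_n-n}\setminus\Pi^n$ have mass $o(m_n(t_n))$, while $\nu_n(\Pi^n)/m_n(t_n)\to1$. So only the paths to $w\in\Pi^n$ matter in the limit. Hence $j$ is bounded and vanishes at distance $>R_0+1$ from $\ell$.\vspace{1mm}

Step 2: $u=0$. Let $\Pi$ be a half-plane whose closure in $\IH\cup\partial\IH$ is disjoint from that of $\ell$. By (\ref{lim}), Proposition \ref{p:coer} applies with the weights
$$
\min\big(e^{-\kappa d(\cdot,\Pi)},\,\Lambda e^{-\kappa d(\cdot,y)}\big),\qquad\Lambda>0.
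$$
The weighted norm of $j$ is bounded independently of $\Lambda$, since $d(\cdot,\Pi)$ grows linearly along $\ell$. Letting $\Lambda\to\infty$ shows that
\begin{equation}\label{half}
(u,k)\text{ is square summable over }\Pi .
\end{equation}
Let $R_1$ exceed $R_0+1$ plus the diameter of a face. If moreover $\partial\Pi$ is an axis and $d(\Pi,\ell)\geq R_1$, then Proposition \ref{p:rell} applies to $(1_\Pi u,1_\Pi k)$ with $R=R_1$. So $u$ vanishes at the vertices of $\Pi$ at distance at least $R_1$ from $\partial\Pi$. By the density in (G2), every vertex at distance at least $2R_1+2$ from $\ell$ is of this kind for some $\Pi$. Now Lemma \ref{l:uc} with $R=0$ gives $u=0$, and thus $j=-dk$.\vspace{1mm}

Step 3: The flux. Let $\ell'$ be a geodesic which crosses $\ell$ and contains no vertex. Take a long segment of $\ell'$, extending far to both sides of $\ell$, with endpoints inside faces $f,f'$. Let $\mathcal C$ be the set of edges crossing this segment, oriented towards the side of $\ell'$ on which $\ell$ ends. For large $n$ and all $w\in\Pi^n$, the path from $o_n$ to $w$ crosses $\ell'$ only within the segment, so that $\sum_{e\in\mathcal C}p_w(e)=1$. By (\ref{defj}) and Step 1,
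$$
1=\Big\|\sum_{e\in\mathcal C}j(e)\Big\|=\Big\|\sum_{e\in\mathcal C}dk(e)\Big\|=\|k(f)-k(f')\| .
$$
By (\ref{half}), the right hand side tends to $0$ as the segment exhausts $\ell'$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:res}]
For $|z|>q+1$ the exponential bound follows from the Neumann series, so let $|z|\leq q+1$. Choose $c_0\in(0,\kappa/2]$ with $e^{c_0R}\leq2$ and $e^{-2c_0R}\geq1-1/R$. Let $t_*$ maximize $e^{c_0s}m(s)$ on some interval $[0,T]$. Then $m(t_*)>0$, and $m(s)\leq e^{c_0(t_*-s)}m(t_*)$ for all $s\leq t_*$. If $t_*\geq2R$, then $t=t_*-R$ satisfies (\ref{ca}) and (\ref{cb}), contrary to Lemma \ref{l:leak}. So $t_*<2R$. Since $T$ was arbitrary, $m(s)\leq e^{2c_0R}e^{-c_0s}$ for all $s$. Applying (\ref{local}) to a ray through $x$ with $t=d(o,x)$ gives $|g(x)|^2\leq Ce^{-c_0d(o,x)}$. This is the first estimate.

Let $G_n(z)$ be the part of the kernel of $G(z)$ on $\{n\leq d(x,y)<n+1\}$. The first estimate gives $\|G_n(z)\|_{1\to\infty}\leq Ce^{-cn}$. The second estimate and (G3) give $\|G_n(z)\|_{2\to2}\leq C(1+n)^C$. By the Riesz--Thorin theorem, for each $r>2$ there are $C_r,c_r>0$ with
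\begin{equation}\label{shell}
\|G_n(z)\|_{r'\to r}\leq C_re^{-c_rn}.
\end{equation}
Summing over $n$ proves (\ref{sob}).
\end{proof}

\section{The dispersive estimates}

\subsection{Singularities of the resolvent}
From now on $B$ is fixed, and constants may depend on it. Let $c$ be as in Theorem \ref{t:res}. Let $\mathscr B$ denote either the space of kernels with finite norm $\sup_{x,y}e^{c\,d(x,y)/2}|K(x,y)|$, or the space of bounded operators $\ell^{r'}\to\ell^r$ for some $r>2$.

\begin{prop}\label{p:puis}
For each $E\in\IR$ there is an integer $m\geq1$ with the following property. For each choice of $\mathscr B$ there is a holomorphic $\mathscr B$-valued function $K$ near $0\in\IC$ such that $G(E+\tau^m)=K(\tau)$ for small $\tau$ with $0<\arg\tau<\pi/m$.
\end{prop}

\begin{proof}
Fix $o\in X$ and write $|x|:=d(o,x)$. Let $Y_\alpha$ be the space of functions on $X$ with finite norm $\sup_xe^{\alpha|x|}|f(x)|$, and put $Y:=Y_{c/2}$. The inclusion $Y_\alpha\subset Y$ is compact for $\alpha>c/2$. By Theorem \ref{t:res}, the functions $g_z:=G(z)\delta_o$, $\operatorname{Im}z>0$, lie in a closed ball $\mathcal K$ of $Y_c$, which is compact in $Y$. They are holomorphic in $z$ pointwise, hence also in $Y$.

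For $a\in X$ let $V_a$ be a scalar multiple of a magnetic translation with $V_a\delta_o=\delta_a$. Then $G(z)(x,a)=V_ag_z(x)$. For $x\neq o$ let $\varphi_x$ be the indicator function of the points closer to $x$ than to $o$. Define $Q(f,g)(o):=0$ and
$$
Q(f,g)(x):=\sum_{a\in X}\sum_{b\sim a}V_af(x)\,e^{i\theta(a,b)}\big(\varphi_x(b)-\varphi_x(a)\big)g(b),\qquad x\neq o.
$$
The identity $\varphi_xG-G\varphi_x=G(H\varphi_x-\varphi_xH)G$, evaluated at $(x,o)$, reads
\begin{equation}\label{sd}
g_z=g_z(o)\delta_o+Q(g_z,g_z).
\end{equation}
Only edges meeting the perpendicular bisector of $[o,x]$ contribute to $Q(f,g)(x)$. Boundedly many of them have distance in $[l,l+1)$ from the midpoint of $[o,x]$, and for these $d(x,a),|b|\geq|x|/2+l-C$ by (G4). Thus $Q$ is a bounded bilinear map
$$
Y_\alpha\times Y_\beta\longrightarrow Y_{(\alpha+\beta)/2},\qquad\alpha,\beta>0 .
$$
In particular, for $g\in\mathcal K$ the operator $\mathcal A(g)f:=f(o)\delta_o+Q(f,g)+Q(g,f)$ maps $Y$ boundedly into $Y_{3c/4}$. So it is compact on $Y$.

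The operator $H$ is bounded on $Y$. Choose $z_0$ in the upper half-plane with $|z_0|>\|H\|_{Y\to Y}$, and define a holomorphic map $\Phi:\IC\times Y\to Y$ by
$$
\Phi(z,g):=g-g(o)\delta_o-Q(g,g)+\mathcal A(g_{z_0})(H-z_0)^{-1}\big((H-z)g-\delta_o\big).
$$
By (\ref{sd}), $\Phi(z,g_z)=0$. The derivative
$$
\partial_g\Phi(z,g)=1-\mathcal A(g)+\mathcal A(g_{z_0})(H-z_0)^{-1}(H-z)
$$
is the identity plus a compact operator for $g\in\mathcal K$, and it is the identity at $(z_0,g_{z_0})$. Theorem \ref{t:app} yields $m$ and a holomorphic $\tilde g:\{|\tau|<\tau_0\}\to Y$ with $\tilde g(\tau)=g_{E+\tau^m}$ in the sector $0<\arg\tau<\pi/m$. After shrinking $\tau_0$, $\tilde g$ is bounded. The kernel $K(\tau)(x,a):=V_a\tilde g(\tau)(x)$ settles the first choice of $\mathscr B$.

For the second choice let $K_n(\tau)$ be the part of $K(\tau)$ on $\{n\leq d(x,a)<n+1\}$. The function $\log\|K_n(\tau)\|_{r'\to r}$ is subharmonic. It is at most $C+n$ on the disc, by volume growth and Schur's test. It is at most $\log C_r-c_rn$ on the sector, by (\ref{shell}). In the disc slit along the radius $\arg\tau=\pi/(2m)$, the harmonic measure of the outer circle tends to $0$ as $\tau\to0$. By the two constants theorem, $\|K_n(\tau)\|_{r'\to r}\leq C_r'e^{-c_rn/2}$ on a smaller disc which does not depend on $n$. There $\sum_nK_n(\tau)$ converges uniformly in $\mathscr B$.
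\end{proof}

\subsection{Proof of Theorem \ref{t:disp} and Corollary \ref{c:str}}

\begin{proof}[Proof of Theorem \ref{t:disp}]
By Proposition \ref{p:puis} and Stone's formula,
$$
e^{itH}=\int_\IR e^{it\lambda}\rho(\lambda)\,d\lambda,\qquad\rho(\lambda):=\frac{G(\lambda+i0)-G(\lambda+i0)^*}{2\pi i},
$$
where $\rho:\IR\to\mathscr B$ is continuous and compactly supported. On either side of each $E$ it is a convergent power series in $|\lambda-E|^{1/m}$. By compactness, $\rho$ is analytic off a nonempty finite set $\mathcal T$, and there is $\delta\in(0,1/2]$, independent of $\mathscr B$, with
$$
\|\rho^{(l)}(\lambda)\|_{\mathscr B}\leq C\operatorname{dist}(\lambda,\mathcal T)^{\delta-l},\qquad l=1,2 .
$$
For $|t|\geq1$ integrate by parts once, which gives a factor $1/t$. The integral of $e^{it\lambda}\rho'(\lambda)$ over the $1/|t|$-neighborhood of $\mathcal T$ is $O(|t|^{-\delta})$. Over the complement, a second integration by parts gives $O(|t|^{-1}|t|^{1-\delta})$. So $\|e^{itH}\|_{\mathscr B}\leq C(1+|t|)^{-1-\delta}$. The two choices of $\mathscr B$ give (\ref{i2}) and (\ref{disp}).
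\end{proof}

\begin{proof}[Proof of Corollary \ref{c:str}]
Use (\ref{disp}) with the exponent $\min(r,r_1)$. Its right hand side lies in $L^1(\IR)\cap L^\infty(\IR)$ and $b'\leq2\leq a$. So Young's inequality gives the estimate for the Duhamel term, and the $TT^*$ argument gives the homogeneous estimate.

For the uniformity in $B$, let $h=0$, $2<r<\infty$ and $1/r+1/s=1/2$. By (\ref{sob}), $\|wG(z)w\|_{2\to2}\leq C_r\|w\|_s^2$ for $w\geq0$. Kato's theory of smooth operators \cite{Ka} gives
$$
\int_\IR\|w\psi(t)\|_2^2\,dt\leq C_r\|w\|_s^2\|f\|_2^2 .
$$
Taking the supremum over $w$ bounds $\psi$ in $\ell^r_xL^2_t$. The Fourier transform of $\psi(\cdot,x)$ is supported in $[0,2q]$, so Bernstein's inequality bounds $\psi$ in $L^r_t\ell^r_x$, uniformly in $B$. All pairs $a,r>2$ follow by interpolation with the bound in $L^\infty_t\ell^2_x$ and the inclusions of the spaces $\ell^r$.
\end{proof}

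\subsection{Proof of Theorem \ref{t:scat}}
Write $q-L'=H+V$, and put $w(x):=\sum_y|V(x,y)|$ and $M:=w^{1/2}$. Then $\|w\|_s\leq C(\|v\|_s+\|\vartheta\|_s)$, and $V=MV_0M$ with $\|V_0\|_{2\to2}\leq1$ by Schur's test. With $r_0:=2s/(s-1)$, the operators $M:\ell^{r_0}\to\ell^2$ and $M:\ell^2\to\ell^{r_0'}$ are compact. For nonreal $z$ the operator $A(z):=1+V_0MG(z)M$ is invertible, and
\begin{equation}\label{bs}
(H+V-z)^{-1}=G(z)-G(z)MA(z)^{-1}V_0MG(z).
\end{equation}
By Proposition \ref{p:puis} and the analytic Fredholm theorem, $A(E+\tau^m)^{-1}$ extends meromorphically to a neighborhood of $\tau=0$, for each real $E$. So the set of $E$ for which $A(E+i0)$ is not invertible is closed and discrete. It is also bounded, hence finite. Let $\mathcal N$ be its image under $E\mapsto q-E$.

At all other $E$, formula (\ref{bs}) shows that Proposition \ref{p:puis} holds for $H+V$ with values in the operators $\ell^{r'}\to\ell^r$, first for $2<r\leq r_0$ and then, by inclusion, for all $r>2$. Thus the spectrum of $L'$ is purely absolutely continuous off $\mathcal N$. The proof of Theorem \ref{t:disp} then gives the estimate for $\exp(-itL')\phi(L')$. Moreover, $M$ is locally smooth for both $L_B$ and $L'$ off $\mathcal N$. So the wave operators exist and are complete, by \cite[Theorems XIII.30 and XIII.31]{RS}. This proves a).

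If $\|w\|_s$ is small, then (\ref{sob}) gives $\|A(z)-1\|\leq1/2$ for all $z$ and $B$. Thus $\mathcal N=\emptyset$, and (\ref{bs}) gives (\ref{sob}) for $L'$. Part b) now follows from a) and the proof of Corollary \ref{c:str}.\qed

\appendix
\section{Puiseux expansions}

The following consequence of the local theory of analytic sets \cite{Ch} was used in Proposition \ref{p:puis}. We write $\IC_+$ for the open upper half-plane.

\begin{thm}\label{t:app}
Let $Y$ be a complex Banach space, $\mathcal K\subset Y$ compact, and $\Phi:\IC\times Y\to Y$ holomorphic. Assume that $1-\partial_g\Phi(z,g)$ is a compact operator for all $z\in\IC$, $g\in\mathcal K$. Let $z\mapsto g_z\in\mathcal K$ be holomorphic on $\IC_+$ with $\Phi(z,g_z)=0$, and let $\partial_g\Phi(z_0,g_{z_0})$ be invertible for some $z_0\in\IC_+$. Then for each $E\in\IR$ there are $m\geq1$ and a holomorphic $Y$-valued function $\tilde g$ near $0$ such that $g_{E+\tau^m}=\tilde g(\tau)$ for small $\tau$ with $0<\arg\tau<\pi/m$.
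\end{thm}

\begin{proof}
By the analytic Fredholm theorem, $\partial_g\Phi(z,g_z)$ is invertible for all $z$ outside a discrete subset of $\IC_+$. For these $z$, the zero set of $\Phi$ coincides near $(z,g_z)$ with the graph of $g$, by the implicit function theorem.

Let $g_*$ be a cluster point of $g_z$ as $z\to E$. Then $\Phi(E,g_*)=0$, and $\partial_g\Phi(E,g_*)$ is Fredholm. By Lyapunov--Schmidt reduction, the zero set of $\Phi$ near $(E,g_*)$ is the homeomorphic image of an analytic subset $\mathcal Z$ of a neighborhood of $(E,0)$ in $\IC\times\IC^n$, under a holomorphic map $(z,\zeta)\mapsto(z,\Psi(z,\zeta))$. Here $\zeta$ is a linear projection of $g-g_*$.

Let $\mathcal Z_1$ be the union of those irreducible components of $\mathcal Z$ which are one-dimensional and on which $z$ is not constant. By the first paragraph, the points $(z,g_z)$ near $(E,g_*)$ correspond to points of $\mathcal Z_1$, except possibly for a discrete set of $z$. As $\mathcal Z_1$ is closed, they all do. The fibre of $\mathcal Z_1$ over $z=E$ is discrete, so $g_*$ is an isolated cluster point. The cluster set is connected, being a decreasing intersection of compact connected sets. Hence $g_z\to g_*$ as $z\to E$.

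Near $(E,0)$ the curve $\mathcal Z_1$ is a finite union of branches $\tau\mapsto(E+\tau^{m_l},\zeta_l(\tau))$ with $\zeta_l$ holomorphic. So on a small half-disc around $E$, the coordinate $\zeta$ of $g_z$ agrees at each point with one of finitely many holomorphic functions $\zeta_l(\epsilon(z-E)^{1/m_l})$, $\epsilon^{m_l}=1$. By the identity theorem it agrees with one of them throughout. Composing with $\Psi$ completes the proof.
\end{proof}

\end{document}
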